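\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\dd}{\mathrm d}
\newcommand{\ii}{\mathrm i}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\alt}{alt}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\tr}{tr}

\title[Tilted stationary measures for the open KPZ]{Tilted stationary measures and large-time cumulants of the open KPZ equation}
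\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For all real boundary parameters and every interval length, we determine the stationary measure of the open KPZ equation biased by $e^{sh}$, $s\in\R$. It is the law of the top curve in an infinite chain of interacting Brownian motions. At $s=0$ the chain breaks after two curves, which gives the known description of the stationary measure. The normalizing constant of the chain determines the large deviations of the height. For positive boundary parameters, a dual representation of the chain leads to a closed integral equation. This proves the formula for all large-time cumulants predicted by Barraquand and Le Doussal.
\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{Background}
Fix $L>0$ and $u,v\in\R$. The open KPZ equation on $[0,L]$, driven by a space-time white noise $\xi$, is the formal problem
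\[
\partial_th=\tfrac12\partial_x^2h+\tfrac12(\partial_xh)^2+\xi,\qquad
\partial_xh|_{x=0}=u,\quad \partial_xh|_{x=L}=-v .
\]
Following \cite{CS,Par19}, we set $h_t=\log Z_t$, where $Z$ is the mild solution of
\begin{equation}\label{SHE}
\partial_tZ=\tfrac12\partial_x^2Z+Z\xi,\quad
\partial_xZ|_{0}=(u-\tfrac12)Z|_0,\quad \partial_xZ|_{L}=-(v-\tfrac12)Z|_L .
\end{equation}
We write $\E_h$ for the expectation when $h_0=h$. For $f\in C[0,L]$ let
\[
\av f=\int_0^Lf(x)\,\dd x,\qquad \|f\|=\max|f|,\qquad \bar f=f-f(0),
\]
and let $C_0=\{f:f(0)=0\}$. Throughout, $B,B_1,B_2,\dots$ are independent standard Brownian motions on $[0,L]$, and $W$ is their common law on $C_0$.

A stationary measure is an invariant law of the process $\bar h_t$. Bryc, Kuznetsov, Wang and Weso{\l}owski \cite{BKWW} identified it for $L=1$, $u+v>0$ and $\min\{u,v\}>-1$. (Their parameters are $\mathsf c=2u$ and $\mathsf a=2v$.) It is the law of a Brownian motion plus the increments of an independent Doob transform of a killed Brownian motion. Their proof inverts the Laplace transform of Corwin and Knizel \cite{CK} by means of a dual representation. By \cite{BLD22,BK}, the same measure is the law of $B_1$ under the density proportional to
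\begin{equation}\label{two}
e^{-v(B_1(L)-B_2(L))}\av{e^{B_2-B_1}}^{-u-v}.
\end{equation}
The restrictions on the parameters have since been removed. Himwich \cite{Him} treated all $L>0$ and $u+v>0$, and Dunlap, Gu and Rosati \cite{DGR} treated all $L,u,v$. See \cite{BCY} for an earlier conditional proof, \cite{SY} for a short proof, and \cite{HW} for Laplace transforms when $u+v<0$. Uniqueness is due to \cite{KM,Par22}.

The stationary measure describes an interface that grows at its typical speed. Other speeds are selected by an exponential bias. For $s\in\R$ and $h\in C_0$, put
\[
\cP_tf(h)=\E_h\big[e^{sh_t(0)}f(\bar h_t)\big].
\]

\begin{definition}
A probability measure $\ell$ on $C_0$ is \emph{$s$-stationary} if for each $t>0$ there is a finite constant $c_t$ such that $\ell\cP_t=c_t\ell$.
\end{definition}

Thus $0$-stationary means stationary. Our goal is to extend the description in \cite{BKWW,DGR} from $s=0$ to every real $s$, and to compute $c_t$.

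As far as we know, rigorous formulas for the growth of the height have reached only the first two cumulants. Barraquand \cite{Bar} computed the speed. Contreras Hip, Das and Zitridis \cite{HDZ} expressed the asymptotic variance through the stationary measure when $u,v\ge0$. Barraquand and Le Doussal \cite{BLD25} predicted a functional equation for all cumulants. They derived it non-rigorously, from the replica method of Brunet and Derrida \cite{BD} and from formulas for the open exclusion process \cite{GLMV}.

\subsection{Main results}
For real $s_1,\dots,s_n$, define
\begin{multline}\label{wn}
w_n(s_1,\dots,s_n)=\prod_{k=1}^n e^{-v(B_{2k-1}(L)-B_{2k}(L))}\av{e^{B_{2k}-B_{2k-1}}}^{s_k-u-v}\\
\times\prod_{k=2}^n\av{e^{B_{2k-1}-B_{2k-2}}}^{s_k}.
\end{multline}

\begin{theorem}\label{T1}
Let $L>0$ and $s,u,v\in\R$. There is exactly one $s$-stationary measure $\ell_s$. The law of $B_1$ under the density proportional to $w_n(s,\dots,s)$ converges to $\ell_s$ in total variation as $n\to\infty$. Moreover, the limit
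\[
\Lambda(s)=\lim_{n\to\infty}\big(\E\,w_n(s,\dots,s)\big)^{1/n}
\]
exists in $(0,\infty)$.
\end{theorem}

At $s=0$ the weight \eqref{wn} is a product of independent copies of \eqref{two}. So Theorem \ref{T1} contains \cite[Proposition 1.4]{BKWW} and its extension in \cite{DGR}; our proof does not use either. For general $s$, the density of $\ell_s$ and the constant $\Lambda(s)$ come from the leading eigenfunction and eigenvalue of an explicit Hilbert--Schmidt operator, see \eqref{A} and \eqref{ell}.

The next result recovers the growth in time from the dependence of $\Lambda$ on the length of the interval. Put
\[
\kappa=\frac{u^3+v^3}{6}-\frac{u+v}{24}.
\]

\begin{theorem}\label{T2}
For all $L>0$ and $s,u,v\in\R$ we have $\ell_s\cP_t=e^{t\cE(s)}\ell_s$, where
\begin{equation}\label{growth}
\cE(s)=-\frac s{24}+\frac12\int_0^s\partial_L\log\Lambda(r)\,\dd r .
\end{equation}
The function $\cE=\cE_{u,v}$ is real analytic in $(s,u,v)\in\R^3$, and
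\begin{equation}\label{GC}
\cE_{u,v}(s)=\kappa+\cE_{-u,-v}(s-u-v).
\end{equation}
\end{theorem}

To compute $\Lambda$ we use a dual representation, in which the length $L$ becomes a Laplace variable. For $u,v>0$, let
\[
\Psi(y)=\frac{|\Gamma(u+\ii y)\Gamma(v+\ii y)|^2}{|\Gamma(2\ii y)|^2}\,e^{-Ly^2},
\]
and for $\eps>0$ let
\[
S_n(\eps)=\frac{\Gamma(\eps)^n}{n!}\int_{\R_+^n}\prod_{j<k}
\left|\frac{\Gamma(\eps+\ii(y_j-y_k))\Gamma(\eps+\ii(y_j+y_k))}{\Gamma(\ii(y_j-y_k))\Gamma(\ii(y_j+y_k))}\right|^2
\prod_{k=1}^n\Psi(y_k)\frac{\dd y_k}{2\pi}.
\]

\begin{theorem}\label{T3}
For $L,u,v,\eps>0$ and $n\ge1$,
\begin{equation}\label{dual}
\E\,w_n(0,-\eps,\dots,-(n-1)\eps)\;\prod_{k=1}^n\Gamma(k\eps)\Gamma(u+v+(k-1)\eps)=S_n(\eps).
\end{equation}
\end{theorem}

The case $n=1$ is the formula for the normalizing constant in \cite[Section 3.3]{BKWW}. Letting $n\to\infty$ with $n\eps$ fixed leads to a closed equation. Put
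\[
G(y)=2\operatorname{Re}\frac{\Gamma'}{\Gamma}(1+\ii y),\qquad
\cG m(y)=\int_0^\infty\big(G(y-y')+G(y+y')\big)m(y')\frac{\dd y'}{2\pi}.
\]
Let $\mathcal Y$ be the space of continuous functions on $[0,\infty)$ with finite norm $\sup_y e^y|m(y)|$.

\begin{theorem}\label{T4}
Let $L,u,v>0$. For every $s<0$ there is a unique pair $z>0$, $0\le m\in\mathcal Y$ such that
\begin{equation}\label{TBA}
m=\log\big(1+z\Psi e^{\cG m}\big),\qquad \int_0^\infty m(y)\frac{\dd y}{2\pi}=-s.
\end{equation}
For this pair,
\begin{equation}\label{solved}
\cE(s)=-\frac s{24}+\frac12\int_0^\infty y^2m(y)\frac{\dd y}{2\pi},\qquad
z=\frac1{\Gamma(-s)\Gamma(u+v-s)\Lambda(s)} .
\end{equation}
For complex $s$ near $0$, the system \eqref{TBA} has a unique solution near $(z,m)=(0,0)$. This solution is analytic in $s$ and satisfies \eqref{solved}.
\end{theorem}

\subsection{Application to the cumulants of the height}

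\begin{corollary}\label{Cor}
Let $L>0$, $u,v\in\R$, $h\in C[0,L]$ and $x\in[0,L]$. Start the equation from $h$, and let $t\to\infty$.
\begin{enumerate}
\item[(i)] For each real $s$, we have $\log\E_he^{sh_t(x)}=t\cE(s)+O(1)$. The variables $h_t(x)/t$ satisfy a large deviation principle with rate function $a\mapsto\sup_s(sa-\cE(s))$.
\item[(ii)] For each $k\ge1$, the $k$-th cumulant of $h_t(x)$ is $t\cE^{(k)}(0)+O(1)$.
\end{enumerate}
\end{corollary}

Substitute $m(y)=-2U(\ii y)$ and $z=-2\zeta$. Then \eqref{TBA} and the first identity in \eqref{solved} become the system in \cite[Section 1.3.1]{BLD25}, so the cumulants predicted there for $u,v>0$ are correct to all orders. By Theorem \ref{T2}, the cumulants for all other $u,v$ are their analytic continuations, as was also expected in \cite{BLD25}. Theorem \ref{T4} goes beyond the predicted power series, since it covers the whole lower tail $s<0$.

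\begin{remark}
Theorems \ref{T1} and \ref{T2} and Corollary \ref{Cor} hold for all parameters. We prove a closed integral equation only in the range of Theorem \ref{T4} and in its image under \eqref{GC}. Elsewhere $\cE$ is given by \eqref{growth}, or by analytic continuation.
\end{remark}

\begin{remark}
For $s<\min\{0,u+v\}$ the chain has a Markov description like that of \cite{BKWW}. For $x\in\R^{2n}$, let
\[
V(x)=\sum_{j<2n}e^{x_{j+1}-x_j},\qquad \alt(x)=\sum_j(-1)^{j-1}x_j .
\]
Run a Brownian motion in $\R^{2n}$, killed at rate $V$, with the initial gaps $x_j-x_{j+1}$ distributed by Lebesgue measure. Weight it by $e^{s(x_1-x_{2n})-u\alt(x)}$ at time $0$ and by $e^{-v\alt(x)}$ at time $L$. This defines a Doob transform. Integrating out the initial gaps, as in Section \ref{S5}, shows that its increments have density proportional to $w_n(s,\dots,s)$.
\end{remark}

\subsection{Overview of the paper}
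Section \ref{S2} proves a time reversal identity. In Section \ref{S3} we combine it with the symmetry of the polymer kernel to build an operator that commutes with $\cP_t$, and we prove Theorem \ref{T1}. Theorems \ref{T2}, \ref{T3} and \ref{T4} are proved in Sections \ref{S4}, \ref{S5} and \ref{S6}, and Corollary \ref{Cor} in Section \ref{S7}. The Appendix states the known results that we use, labelled (A1)--(A7).

Several ideas come from earlier work. Time reversal is the starting point of \cite{DGR}, and \eqref{GC} is a symmetry of Gallavotti--Cohen type \cite{LS}. Our commuting operator is a continuum counterpart of the transfer matrices for the tilted exclusion process in \cite{GLMV,LP}. Chains of Brownian paths appear in the expansions for the KPZ fixed point in \cite{MP}. The slowly varying exponents in \eqref{dual} imitate Spohn's use of the Dumitriu--Edelman model for the classical Toda chain \cite{Spo}. The limit in Section \ref{S6} is of the kind studied in \cite{NS}.

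\section{Time reversal}\label{S2}
A hat marks an object whose parameters $(s,u,v)$ have been replaced by
\[
(\hat s,\hat u,\hat v)=(s-u-v,-u,-v).
\]
This map is an involution, and $\hat\kappa=-\kappa$.

\begin{proposition}\label{Prev}
For $t>0$ and measurable $\Phi:C_0\times C_0\times\R\to[0,\infty]$,
\begin{multline}\label{rev}
\int e^{-vh(L)}\,\E_h\big[\Phi(h,\bar h_t,h_t(0))\big]\,W(\dd h)\\
=e^{\kappa t}\int e^{vh(L)}\,\hat\E_h\big[e^{-(u+v)h_t(0)}\Phi(-\bar h_t,-h,h_t(0))\big]\,W(\dd h).
\end{multline}
\end{proposition}

\begin{proof}
Consider the exclusion process $H$ of (A4). Denote its jump rates by $r(H,H')$, its total jump rate by $r(H)$, and its transition probabilities by $p_t$. Put $\omega(H)=e^{-\theta(uH(0)+vH(N))}$. Since $a_{-u}=1-a_u=e^{-2u\theta}a_u$, every jump satisfies
\[
\omega(H)r(H,H')=\omega(H')\hat r(-H',-H).
\]
The number of interior maxima of $H$ minus the number of interior minima is $(\eta_1-\eta_N)/2$. Hence
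\begin{align*}
r(H)-\hat r(-H)&=\Big[\frac{\eta_1-\eta_N}2+\Big(a_u-\frac{1+\eta_1}2\Big)+\Big(a_v-\frac{1-\eta_N}2\Big)\Big]\sinh\theta\\
&=(a_u+a_v-1)\sinh\theta=:\gamma,
\end{align*}
which does not depend on $H$. Comparing the density of a trajectory with that of its reflected time reversal, we get
\[
\omega(H)p_t(H,H')=e^{-\gamma t}\omega(H')\hat p_t(-H',-H).
\]
Take $H(0)=0$, replace $t$ by $t/\theta^4$, and sum over $H,H'$. This gives \eqref{rev} for the rescaled process $h^N$ of (A4), with $W$ replaced by the law of $h_0^N$ and $\kappa$ replaced by
\[
\theta^{-4}\Big[(u+v)(\cosh\theta-1)-\tfrac12(\tanh u\theta+\tanh v\theta)\sinh\theta\Big]=\kappa+O(\theta^2).
\]
If $\Phi$ is bounded and continuous with bounded support, then both integrands are bounded and continuous, and (A4) lets us pass to the limit. Such functions determine the two measures in \eqref{rev}.
\end{proof}

\section{Proof of Theorem \ref{T1}}\label{S3}

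\subsection{The transfer operator}
Define
\begin{equation}\label{A}
Af(h)=\E\big[\av{e^{h-B}}^se^{vB(L)}f(B)\big],\qquad T=A\hat A .
\end{equation}
When needed, a subscript shows the value of $s$. The formula makes sense for every $h\in C[0,L]$, and $Af(h+c)=e^{sc}Af(h)$.

The kernel of $A$ is strictly positive and at most $Ce^{C(\|h\|+\|B\|)}$. So $A$ is a Hilbert--Schmidt operator on $L^2(W)$, and for $f\in L^2(W)$ the function $Af$ is continuous and bounded by $C\|f\|_{L^2}e^{C\|h\|}$. After Brownian scaling to $[0,1]$, the operator $A$ is continuously differentiable in $(s,u,v,L)$ and entire in $(s,u,v)$, in the Hilbert--Schmidt norm.

By (A6), $T$ has a simple dominant eigenvalue $\Lambda>0$ with a positive eigenfunction $R$. We use the continuous version $R=\Lambda^{-1}TR$. Since $\hat T=\hat AA$, we have $\hat AR\propto\hat R$ and $A\hat R\propto R$. Define the probability measure
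\begin{equation}\label{ell}
\ell(\dd h)\propto e^{-vh(L)}\hat R(-h)\,W(\dd h).
\end{equation}
Under $\ell$, the variable $\|h\|$ has all exponential moments. The relation $A\hat R\propto R$ allows us to normalize $R$ so that
\begin{equation}\label{R}
R(h)=\int\av{e^{h+g}}^s\,\ell(\dd g).
\end{equation}
In particular,
\begin{equation}\label{Rbd}
C^{-1}\av{e^h}^s\le R(h)\le C\av{e^h}^s .
\end{equation}
By analytic perturbation theory \cite{Kato}, $\Lambda$, $R$ and the density of $\ell$ are continuously differentiable in all parameters, after scaling, and real analytic in $(s,u,v)$.

From \eqref{R} we get $\ell(Af)=\E[R(-B)e^{vB(L)}f(B)]\propto\hat\ell(f)$. Applying this twice gives $\ell T=\Lambda\ell$. Therefore $\Lambda^{-n}T^nf\to\ell(f)R/\ell(R)$ in $L^2(W)$.

Changing the signs of all Brownian motions in \eqref{wn} gives
\begin{equation}\label{chain}
\E[w_n(s_1,\dots,s_n)\mid B_1=h]=e^{-vh(L)}\big(\hat A_{s_1}T_{s_2}\cdots T_{s_n}1\big)(-h).
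\end{equation}
Thus $\Lambda$ is the limit in Theorem \ref{T1}, and the law of $B_1$ converges to $\ell$ in total variation. It remains to show that $\ell$ is the unique $s$-stationary measure.

\subsection{Stationarity}
\begin{lemma}\label{Lint}
For measurable $f\ge0$, we have $\cP_tAf=e^{\kappa t}A\hat\cP_tf$. Consequently $\cP_tTf=T\cP_tf$.
\end{lemma}

\begin{proof}
The symmetry in (A1) gives $\E_h\av{e^{h_t+g}}^s=\E_g\av{e^{g_t+h}}^s$, where $g_t$ is the solution started from $g$. By Tonelli's theorem and then \eqref{rev},
\begin{align*}
\cP_tAf(h)&=\int e^{-vg(L)}f(-g)\,\E_g\big[e^{sg_t(0)}\av{e^{h+\bar g_t}}^s\big]\,W(\dd g)\\
&=e^{\kappa t}\int e^{vg(L)}\av{e^{h-g}}^s\,\hat\E_g\big[e^{\hat sg_t(0)}f(\bar g_t)\big]\,W(\dd g)
=e^{\kappa t}A\hat\cP_tf(h).
\end{align*}
The same identity with hats reads $\hat\cP_t\hat Af=e^{-\kappa t}\hat A\cP_tf$, and the second claim follows.
\end{proof}

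By (A1), two solutions driven by the same noise satisfy
\begin{equation}\label{comp}
\min(h_0-g_0)\le h_t-g_t\le\max(h_0-g_0).
\end{equation}
Together with \eqref{Rbd}, (A2) and Jensen's inequality, this shows that $\cP_tR(h)=\E_hR(h_t)\le C_te^{|s|\|h\|}$. So $\cP_tR\in L^2(W)$. By Lemma \ref{Lint} it is an eigenfunction of $T$ with eigenvalue $\Lambda$, and hence a multiple of $R$ at every point. The multiplier is positive, measurable and multiplicative in $t$. Therefore
\begin{equation}\label{PR}
\cP_tR=e^{t\cE}R
\end{equation}
for some real $\cE=\cE_{u,v}(s)$.

Lemma \ref{Lint} with $f=\hat R$ gives $\cE=\kappa+\hat\cE$, which is \eqref{GC}. Now apply \eqref{rev} with $\Phi(g,g',c)=\hat R(-g)e^{sc}f(g')$:
\begin{align*}
\int e^{-vh(L)}\hat R(-h)\,\cP_tf(h)\,W(\dd h)
&=e^{\kappa t}\int e^{vh(L)}f(-h)\,\hat\cP_t\hat R(h)\,W(\dd h)\\
&=e^{t\cE}\int e^{-vh(L)}\hat R(-h)f(h)\,W(\dd h).
\end{align*}
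Thus
\begin{equation}\label{lP}
\ell\cP_t=e^{t\cE}\ell .
\end{equation}

\subsection{Uniqueness}
Let $\cZ^{(k)}$ be the kernel of (A1) for the time interval $[k-1,k]$, and let $D_k=\max|\log\cZ^{(k)}|$. Fix $d$ such that $\mathbb P(D_1\le d)>0$.

By \eqref{PR}, there is a law $\mathbb Q_h$ of the sequence $(\cZ^{(k)})_{k\ge1}$ whose first $k$ terms have density $e^{-k\cE}R(h_k)/R(h)$ with respect to their original law. Under $\mathbb Q_h$, the sequence $(\bar h_k)$ is a Markov chain with transition operator $f\mapsto e^{-\cE}\cP_1(Rf)/R$.

Let $\ell'$ be $s$-stationary. Restricting the expectation to $\{D_1\le d\}$ and using \eqref{Rbd}, we see that $\cP_11\ge cR$. Hence $\ell'(R)<\infty$. Then \eqref{PR} forces $\ell'\cP_1=e^{\cE}\ell'$, so $R\ell'$ is a finite invariant measure of the chain. It suffices to show that the chain has only one ergodic invariant law.

For $h,g\in C_0$, \eqref{R} and \eqref{comp} give $\mathbb Q_h\le e^{2|s|\|h-g\|}\mathbb Q_g$. So all these laws are equivalent. By \eqref{Rbd}, the conditional density of $\cZ^{(k)}$ given the past is bounded below by a positive constant on $\{D_k\le d\}$. Thus $D_k\le d$ infinitely often, $\mathbb Q_h$-almost surely. By (A7), the solutions started from $h$ and $g$ and driven by the same kernels satisfy $\|\bar h_k-\bar g_k\|\to0$ almost surely.

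Suppose there were two distinct ergodic laws, and choose $h$ and $g$ typical for them. The time averages of a bounded Lipschitz function that separates the two laws would have different limits along $(\bar h_k)$ and $(\bar g_k)$. This is a contradiction. \qed

\section{Proof of Theorem \ref{T2}}\label{S4}
We have already proved \eqref{GC} and \eqref{lP}. To obtain \eqref{growth}, we express the derivatives of $\cE$ and $\Lambda$ through the same boundary quantity. Put $\rho(g)=e^{g(L)}/\av{e^g}$ and
\[
\Theta=\frac{\iint\rho(h+g)\av{e^{h+g}}^s\,\ell(\dd h)\ell(\dd g)}{\iint\av{e^{h+g}}^s\,\ell(\dd h)\ell(\dd g)} .
\]
This is continuous in all parameters and real analytic in $(s,u,v)$.

\begin{lemma}\label{Lv}
With $s,u,L$ fixed, $\partial_v\cE=-s\Theta/2$.
\end{lemma}

\begin{proof}
Let $\phi\in C^2[0,L]$ be positive with $\phi'(0)=\phi'(L)=0$. By (A3) and It\^o's formula, $\av{Z_t\phi}^s-\int_0^t\mathcal L_v(Z_r,\phi)\,\dd r$ is a local martingale, where
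\begin{multline*}
\mathcal L_v(Z,\phi)=\frac s2\av{Z\phi}^{s-1}\Big[\av{Z\phi''}-(u-\tfrac12)Z(0)\phi(0)\\
-(v-\tfrac12)Z(L)\phi(L)+(s-1)\frac{\av{Z^2\phi^2}}{\av{Z\phi}}\Big].
\end{multline*}
Let $h_0$ have law $\ell$. By \eqref{comp} and (A2), the local martingale is square integrable. Both $\av{Z\phi}^s$ and $\mathcal L_v(Z,\phi)$ are homogeneous of degree $s$ in $Z$, so by \eqref{lP} their expectations are proportional to $e^{t\cE}$. It follows that
\begin{equation}\label{inf}
\cE\int\av{e^h\phi}^s\,\ell(\dd h)=\int\mathcal L_v(e^h,\phi)\,\ell(\dd h).
\end{equation}

Let $\ell',\cE'$ correspond to another value $v'$, and let $N_\delta$ be the Neumann heat semigroup on $[0,L]$. Take $\phi=N_\delta e^g$ in \eqref{inf} and integrate over $\ell'(\dd g)$. Subtract the same identity with the roles of $(h,v)$ and $(g,v')$ exchanged. The expressions $\av{e^hN_\delta e^g}$ and $\av{e^h(N_\delta e^g)''}$ are symmetric in $h,g$, so the terms with second derivatives cancel exactly.

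The remaining terms are bounded by $Ce^{C(\|h\|+\|g\|)}$, uniformly in $\delta$. Letting $\delta\to0$, we obtain
\[
(\cE-\cE')\iint\av{e^{h+g}}^s\,\dd\ell\,\dd\ell'
=-\frac s2(v-v')\iint\rho(h+g)\av{e^{h+g}}^s\,\dd\ell\,\dd\ell' .
\]
Divide by $v-v'$ and let $v'\to v$.
\end{proof}

\begin{lemma}\label{LL}
We have $\partial_L\log\Lambda=v^2+s\Theta+\hat s\hat\Theta$.
\end{lemma}

\begin{proof}
Let a superscript $\delta$ refer to the interval $[0,L+\delta]$. We regard $R$ as a function of paths on that interval, by restriction. For a difference $g$ of two independent Brownian motions and real $a$,
\[
\Big(\int_0^{L+\delta}e^g\Big)^a=\av{e^g}^a\big(1+a\delta\rho(g)\big)+O(\delta^{3/2})
\]
in every $L^p$, $p<\infty$. The exponential of $v$ times the increment of $B_1-B_2$ over $[L,L+\delta]$ has mean $e^{v^2\delta}$, and it is independent of the paths on $[0,L]$. Hence $T^\delta R=\Lambda R+\delta T'R+O(\delta^{3/2})$ in $L^2$, where
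\begin{multline*}
T'R(h)=\E\Big[\big(v^2+s\rho(h-B_1)+\hat s\rho(B_1-B_2)\big)\\
\times\av{e^{h-B_1}}^se^{vB_1(L)}\av{e^{B_1-B_2}}^{\hat s}e^{-vB_2(L)}R(B_2)\Big].
\end{multline*}
Integrate against $\ell^\delta$ and use $\ell^\delta T^\delta=\Lambda^\delta\ell^\delta$. After scaling, the density of $\ell^\delta$ converges in $L^2$ to that of $\ell$. So $\partial_L\log\Lambda=\ell(T'R)/\ell(TR)$.

This ratio is the mean of $v^2+s\rho(h-B_1)+\hat s\rho(B_1-B_2)$ under a probability law of $(h,B_1,B_2)$. Integrate out $B_2$ and use \eqref{ell}. The pair $(h,g)=(h,-B_1)$ then has law proportional to $\av{e^{h+g}}^s\ell(\dd h)\ell(\dd g)$, so $\rho(h-B_1)$ has mean $\Theta$. Next integrate out $h$ instead, using \eqref{R}. The pair $(g,g')=(B_1,-B_2)$ has law proportional to $\av{e^{g+g'}}^{\hat s}\hat\ell(\dd g)\hat\ell(\dd g')$, so $\rho(B_1-B_2)$ has mean $\hat\Theta$.
\end{proof}

Fix $u,L$ and view $\cE$ as a function of $(s,v)$. In the direction $(1,1)$, the parameter $\hat s$ is constant and $\hat v$ decreases at unit rate. By \eqref{GC} and Lemma \ref{Lv}, the derivative of $\cE$ in this direction is
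\[
\frac{v^2}2-\frac1{24}+\frac{\hat s\hat\Theta}2 .
\]
Thus $\cE$ has continuous derivatives in two independent directions, so it is continuously differentiable. Subtracting $\partial_v\cE$ and using Lemma \ref{LL}, we find
\[
\partial_s\cE=-\frac1{24}+\frac12\big(v^2+s\Theta+\hat s\hat\Theta\big)=-\frac1{24}+\frac12\partial_L\log\Lambda .
\]
Since $\cE(0)=0$, this proves \eqref{growth} and the analyticity of $\cE$. \qed

\section{Proof of Theorem \ref{T3}}\label{S5}
Let $N=2n$ and $\ev(x)=x_2+x_4+\dots+x_N$. Let $k_L$ be the Toda heat kernel of (A5). For $0<\eta\le1$ and $r\in\R$, set
\begin{gather*}
b(x)=e^{-u\alt(x)-\eps\ev(x)-e^{-x_N}},\qquad
b'(x)=e^{-v\alt(x)-\eta\ev(x)-e^{-x_N-r}},\\
I(\eta,r)=\iint b(x)k_L(x,x')b'(x')\,\dd x\,\dd x' .
\end{gather*}
We compute the limit of $I(\eta,r)$ in two ways, as first $\eta\to0$ and then $r\to\infty$.

\subsection{The spectral side}
We have $2\ev(x)=\sum_jx_j-\alt(x)$. So \eqref{Stade} and the shift rules in (A5) give the Whittaker transforms of $b$ and $b'$. Inserting \eqref{heat}, we get
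\begin{equation}\label{Ieta}
I(\eta,r)=\frac1{N!}\int_{(\ii\R)^N}\Phi(\la)\,e^{r(n\eta-\sum_j\la_j)}\prod_{j<k}\Gamma(\eta-\la_j-\la_k)\,\frac{\dd\la}{(2\pi\ii)^N},
\end{equation}
where
\[
\Phi(\la)=\prod_je^{L\la_j^2/2}\Gamma(u+\la_j)\Gamma(v-\la_j)\prod_{j<k}\frac{\Gamma(\eps+\la_j+\la_k)}{\Gamma(\la_j-\la_k)\Gamma(\la_k-\la_j)} .
\]
Fubini's theorem applies because $|\psi_\la|\le\psi_0$ on the contour, $b\psi_0$ and $b'\psi_0$ are integrable by \eqref{Stade}, and the Gaussian factor controls the integral over $\la$. In particular, $I(\eta,r)<\infty$.

Put
\[
\Phi_\eta(\la)=\Phi(\la)\prod_{j<k}\frac{\Gamma(1+\eta-\la_j-\la_k)}{\la_k-\la_j}.
\]
This function is antisymmetric. It is holomorphic, with Gaussian decay, in a tube around the contour, uniformly in $\eta\in[0,1]$. So it is a Schwartz function on the contour that depends continuously on $\eta\in[0,1]$. By Schur's Pfaffian identity,
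\[
\Phi(\la)\prod_{j<k}\Gamma(\eta-\la_j-\la_k)=\Phi_\eta(\la)\operatorname{Pf}\Big[\frac{\la_k-\la_j}{\eta-\la_j-\la_k}\Big]_{j,k=1}^N .
\]
By antisymmetry, the $(N-1)!!$ terms of the Pfaffian contribute equally to \eqref{Ieta}. With $\sigma_k=\la_{2k-1}+\la_{2k}$, this yields
\[
I(\eta,r)=\frac1{2^nn!}\int_{(\ii\R)^N}\Phi_\eta(\la)\prod_{k=1}^n\Big[(\la_{2k}-\la_{2k-1})\int_{-\infty}^re^{t_k(\eta-\sigma_k)}\dd t_k\Big]\frac{\dd\la}{(2\pi\ii)^N}.
\]
Integrate over $\la$ first. The result is $e^{\eta\sum t_k}$ times a Schwartz function of $(t_1,\dots,t_n)$, so we may let $\eta\to0$ and then $r\to\infty$. Fourier inversion sets every $\sigma_k$ to zero. The limit is
\[
\frac1{2^nn!}\int_{\R^n}\Phi_0(\ii y_1,-\ii y_1,\dots,\ii y_n,-\ii y_n)\prod_{k=1}^n(-2\ii y_k)\frac{\dd y_k}{2\pi}.
\]
In this integrand, each pair $\pm\ii y_k$ contributes $\Gamma(\eps)\Psi(y_k)$. Two different pairs contribute
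\[
\prod_{\pm,\pm}\frac{\Gamma(\eps\pm\ii y_j\pm\ii y_k)}{\Gamma(\pm\ii y_j\pm\ii y_k)^2}\cdot
\frac{\prod_{\pm,\pm}\Gamma(1\pm\ii y_j\pm\ii y_k)}{(y_j^2-y_k^2)^2}
=\prod_{\pm,\pm}\frac{\Gamma(\eps\pm\ii y_j\pm\ii y_k)}{\Gamma(\pm\ii y_j\pm\ii y_k)} .
\]
The integrand is even in each variable, so the limit equals $S_n(\eps)$.

\subsection{The Brownian side}
Let
\[
I_*=\iint b(x)k_L(x,x')e^{-v\alt(x')}\,\dd x\,\dd x' .
\]
Use the Feynman--Kac definition of $k_L$ and the variables $x_N$ and $d_j=x_j-x_{j+1}$. We have
\[
(u+v)\alt(x)+\eps\ev(x)=n\eps x_N+\sum_{j<N}p_jd_j,
\]
with $p_{2k-1}=u+v+(k-1)\eps$ and $p_{2k}=k\eps$. The integral over $x_N$ gives $\Gamma(n\eps)$. The integral over $d_j$ is
\[
\int_\R\exp\big(-p_jd_j-e^{-d_j}\av{e^{B_{j+1}-B_j}}\big)\,\dd d_j=\Gamma(p_j)\av{e^{B_{j+1}-B_j}}^{-p_j}.
\]
Thus $I_*$ is the left side of \eqref{dual}, and in particular it is finite.

Finally, $e^{-\eta\ev}\le1+e^{-\ev}$ and $I(1,r)<\infty$. Dominated convergence in $\eta$, followed by monotone convergence in $r$, gives $I(\eta,r)\to I_*$. Hence $I_*=S_n(\eps)$. \qed

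\section{Proof of Theorem \ref{T4}}\label{S6}
In this section $u,v>0$ and $P=-s>0$. We identify a function $m$ with the measure $m(y)\,\dd y/2\pi$ on $\R_+$, and integrals of functions refer to $\dd y/2\pi$. The operator $\cG$ then also acts on measures. Put
\[
\cH(\mu)=\frac12\int\cG\mu\,\dd\mu,\qquad \Xi(f)=-\int\operatorname{Li}_2(-f).
\]

\subsection{The integral equation}
The classical formula
\[
G(y)=G(0)+2\int_0^\infty\frac{1-\cos ty}{e^t-1}\,\dd t
\]
shows that $G\ge G(0)$ and $|G'|\le\pi^2/3$. It also shows that a signed measure $\nu$ with zero mass and finite first moment satisfies
\[
\cH(\nu)=-2\int_0^\infty\Big(\int\cos ty\,\nu(\dd y)\Big)^2\frac{\dd t}{e^t-1}\le0 .
\]
So if $\mu$ and $m$ have equal masses, then
\begin{equation}\label{concave}
\cH(\mu)\le\int\cG m\,\dd\mu-\cH(m).
\end{equation}
Let $\sigma(a)=\int_0^a\log(e^b-1)\,\dd b$. For $0\le m\in\mathcal Y$, define
\[
\mathcal J(m)=\int\big(m\log\Psi-\sigma(m)\big)+\cH(m).
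\]

\begin{lemma}\label{Lvar}
The system \eqref{TBA} has a unique solution with $z>0$ and $0\le m\in\mathcal Y$. This $m$ maximizes $\mathcal J$ among nonnegative elements of $\mathcal Y$ of mass $P$. With $f=z\Psi e^{\cG m}$,
\begin{equation}\label{Jval}
\mathcal J(m)=\Xi(f)-P\log z-\cH(m).
\end{equation}
\end{lemma}

\begin{proof}
Let $\mathcal K$ be the set of functions $\phi$ on $[0,\infty)$ with $\phi(0)=0$ and Lipschitz constant at most $2\pi^2P/3$. It is convex, and it is compact for locally uniform convergence. For $\phi\in\mathcal K$, exactly one $z_\phi>0$ gives $m_\phi=\log(1+z_\phi\Psi e^\phi)$ the mass $P$. The map $\phi\mapsto\cG m_\phi-\cG m_\phi(0)$ sends $\mathcal K$ into itself. It is continuous by the Gaussian decay of $\Psi$. The Schauder--Tychonoff theorem gives a fixed point, and hence a solution.

Now let $(z,m)$ be any solution. For $c>0$, the function $a\mapsto a\log c-\sigma(a)$ has its unique maximum at $a=\log(1+c)$, with value $-\operatorname{Li}_2(-c)$. If $\tilde m$ has mass $P$, then \eqref{concave} gives
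\[
\mathcal J(\tilde m)\le\int\big(\tilde m\log f-\sigma(\tilde m)\big)-P\log z-\cH(m)\le\Xi(f)-P\log z-\cH(m).
\]
Equality holds exactly when $\tilde m=m$. This proves the remaining claims.
\end{proof}

\subsection{Asymptotics of the chain}
Define
\begin{equation}\label{F}
\mathcal F(P,L)=\int_0^P\log\big(\Gamma(p)\Gamma(u+v+p)\Lambda(-p)\big)\,\dd p .
\end{equation}
This function is continuously differentiable for $P,L>0$.

\begin{lemma}\label{Lslow}
If $\eps\to0$ and $n\eps\to P$, then $\eps\log S_n(\eps)\to\mathcal F(P,L)$.
\end{lemma}

\begin{proof}
By \eqref{chain}, the expectation in \eqref{dual} is the value of the constant function $T_0T_{-\eps}\cdots T_{-(n-1)\eps}1$. The gamma factors in \eqref{dual} give Riemann sums. It is therefore enough to show that, after each $T_s$ is divided by $\Lambda(s)$, the logarithm of this product is $o(n)$.

For $s\in[-P-1,0]$, let $r_s=R_s/\ell_s(R_s)$ and $\Pi_sf=\ell_s(f)r_s$. All norms in this proof refer to $L^2(W)$. By continuity and compactness, $\|(T_s/\Lambda(s))^j-\Pi_s\|\to0$ uniformly in $s$ as $j\to\infty$. Fix a small $\delta>0$, and choose $M$ so that this norm is at most $\delta$ for $j\ge M$.

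Cut the normalized product into blocks with lengths between $M$ and $2M$. For small $\eps$, each block is within $2\delta$ of $\Pi_s$ for every $s$ in the block, and $r_s$ varies by at most $\delta$ over two adjacent blocks. Let $K=1+\sup_s\|r_s\|$. Suppose that $\|f-r_s\|\le3K\delta$, with $s$ in one block. Then the next block maps $f$ to $(1+O(\delta))f'$, where $\|f'-r_{s'}\|\le3K\delta$ and $s'$ belongs to that next block. The implied constant does not depend on $\delta$ or $M$.

The first block maps $1$ to within $2\delta$ of $r_s$, because $\ell_s(1)=1$. At the other end $r_0=1$. So the logarithm of the normalized product is $O(n\delta)$, and $\delta$ is arbitrary.
\end{proof}

\subsection{Asymptotics of the dual integral}
\begin{lemma}\label{Lgas}
If $m$ solves \eqref{TBA}, then $\mathcal F(P,L)=\mathcal J(m)$.
\end{lemma}

\begin{proof}
The second derivative of $\log\Gamma$ is bounded on $\operatorname{Re}w\ge1$. Hence, uniformly in $y$,
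\[
\Big|\frac{\Gamma(\eps+\ii y)}{\Gamma(\ii y)}\Big|^2=\frac{y^2}{y^2+\eps^2}\,e^{\eps G(y)+O(\eps^2)} .
\]
Let $C_\eps(y,y')=[2\pi(\eps+\ii(y-y'))]^{-1}$. Cauchy's determinant formula gives
\[
\det[C_\eps(y_j,y_k)]_{j,k=1}^n=(2\pi\eps)^{-n}\prod_{j<k}\frac{(y_j-y_k)^2}{(y_j-y_k)^2+\eps^2}.
\]
Write $\mu=\eps\sum_j\delta_{y_j}$. For bounded $n\eps$, it follows that
\begin{equation}\label{gas}
S_n(\eps)=\frac1{n!}\int_{\R_+^n}\det[C_\eps(y_j,y_k)]\,e^{\cH(\mu)/\eps+\mathcal R}\prod_j\Psi(y_j)\,\dd y_j,
\end{equation}
where
\[
\mathcal R=O(1)-\frac\eps2\sum_jG(2y_j)-\sum_{j<k}\log\Big(1+\frac{\eps^2}{(y_j+y_k)^2}\Big).
\]
The remainder $\mathcal R$ is bounded above. It is also bounded below when all the points lie in a fixed compact subset of $(0,\infty)$.

\emph{Upper bound.} Let $\Delta_\eps$ be the Fredholm determinant in Lemma \ref{Szego}. Take $\eps=P/n$. By \eqref{concave} and \eqref{gas},
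\[
S_n(\eps)\le Cz^{-n}e^{-\cH(m)/\eps}\Delta_\eps(f).
\]
Lemmas \ref{Lslow} and \ref{Szego}, together with \eqref{Jval}, give $\mathcal F(P,L)\le\mathcal J(m)$.

\emph{Lower bound.} Let $f_\delta$ and $m_\delta$ be the restrictions of $f$ and $m$ to $[\delta,1/\delta]$, and let $P_\delta$ be the mass of $m_\delta$. Consider the point process whose $n$-point configurations have density
\[
\frac{1}{n!\,\Delta_\eps(f_\delta)}\det[C_\eps(y_j,y_k)]\prod_jf_\delta(y_j),\qquad n\ge0 .
\]
For continuous $g$ and real $\tau$, Lemma \ref{Szego} gives
\[
\eps\log\E\exp\Big(\frac\tau\eps\int g\,\dd\mu\Big)\longrightarrow\Xi(f_\delta e^{\tau g})-\Xi(f_\delta).
\]
The derivative of the limit at $\tau=0$ is $\int gm_\delta$. By Chernoff's bound, $\mu\to m_\delta$ weakly, in probability.

Hence there is an event of probability at least $1/2$ on which the mass of $\mu$ and the quantity $\cH(\mu)-\int\cG m\,\dd\mu$ are within $o(1)$ of their values at $m_\delta$. On this event the number of points takes $O(1/\eps)$ values. So for some $n=n(\eps)$ with $n\eps\to P_\delta$, the part of the event with exactly $n$ points has probability at least $c\eps$. Restricting \eqref{gas} to this part, we get
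\[
S_n(\eps)\ge c'\eps\,\Delta_\eps(f_\delta)\,z^{-n}\exp\Big(\frac1\eps\Big[\cH(m_\delta)-\int m_\delta\,\cG m+o(1)\Big]\Big).
\]
By Lemmas \ref{Lslow} and \ref{Szego},
\[
\mathcal F(P_\delta,L)\ge\Xi(f_\delta)-P_\delta\log z+\cH(m_\delta)-\int m_\delta\,\cG m .
\]
As $\delta\to0$, the right side tends to \eqref{Jval}.
\end{proof}

\subsection{End of the proof}
By Lemmas \ref{Lvar} and \ref{Lgas}, $\mathcal F(P,L)$ is the maximum of $\mathcal J$ at mass $P$. Using the same $m$ at another length $L'$ gives
\[
\mathcal F(P,L')\ge\mathcal F(P,L)-(L'-L)\int y^2m,
\]
with equality at $L'=L$. Since $\mathcal F$ is differentiable, $\partial_L\mathcal F=-\int y^2m$. By \eqref{growth} and \eqref{F}, we have $\cE(-P)=P/24-\frac12\partial_L\mathcal F$. This is the first identity in \eqref{solved}.

Similarly, $\mathcal F(cP,L)\ge\mathcal J(cm)$ for $c>0$, with equality at $c=1$. Therefore
\[
P\,\partial_P\mathcal F=\int m\big(\log\Psi+\cG m-\log(e^m-1)\big)=-P\log z .
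\]
By \eqref{F}, this is the second identity.

Finally, we have $|\cG m(y)|\le C(1+y)\|m\|_{\mathcal Y}$, and $\Psi$ has Gaussian decay. So $(z,m)\mapsto\log(1+z\Psi e^{\cG m})$ is analytic near the origin of the complex Banach space $\mathbb C\times\mathcal Y$. The implicit function theorem gives a unique small solution $m_z=z\Psi+O(z^2)$ of the first equation in \eqref{TBA}. The map $z\mapsto s=-\int m_z$ is invertible near $0$. For small $z>0$, the function $m_z$ is real, hence nonnegative, so it is the solution in Lemma \ref{Lvar}. Both sides of each identity in \eqref{solved} are analytic near $s=0$, and they agree for small $s<0$. They therefore agree near $0$. \qed

\section{Proof of Corollary \ref{Cor}}\label{S7}
By \eqref{lP},
\[
\int\E_g\big[e^{sg_t(x)}\big]\,\ell_s(\dd g)=e^{t\cE(s)}\int e^{sg(x)}\,\ell_s(\dd g).
\]
By \eqref{comp}, the ratio of $\E_ge^{sg_t(x)}$ to $\E_he^{sh_t(x)}$ lies between $e^{-|s|\|g-h\|}$ and $e^{|s|\|g-h\|}$. Both bounds are integrable under $\ell_s$, which proves the first claim of (i). The large deviation principle follows from the G\"artner--Ellis theorem, since $\cE$ is finite and differentiable on $\R$.

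For (ii) we need complex $s$, and we follow Le Page's method for products of random matrices \cite{LeP}. Equip the probability measures on $[0,L]$ with the Hilbert distance of (A7). Let $\mathcal B$ be the Banach space of bounded Borel functions on this set that have a finite Lipschitz constant $[F]$, with norm $\sup|F|+[F]$. Define
\[
Q_{s,t}F(\nu)=\E\Big[\av{\cZ_t\nu}^sF\Big(\frac{\cZ_t\nu}{\av{\cZ_t\nu}}\Big)\Big],\qquad
F_s(\nu)=\Big(\int e^h\,\dd\nu\Big)^s .
\]
The symmetry in (A1) gives $\E_he^{sh_t(x)}=Q_{s,t}F_s(\delta_x)$.

The function $\nu\mapsto\log\av{\cZ_t\nu}$ is $1$-Lipschitz. Its modulus is at most $\max_y|\log\int\cZ_t(x',y)\,\dd x'|$. By (A1) and (A2), this bound has all exponential moments, uniformly in $t\in[1,2]$. Expanding in powers of $s$, we see that $s\mapsto Q_{s,t}$ is entire in the operator norm on $\mathcal B$, with bounds uniform in $t\in[1,2]$.

By (A7), $[Q_{0,1}^jF]\le(\E\tanh D_1)^j[F]$. Also, the oscillation of $Q_{0,1}^jF$ is at most
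\[
\|F\|_{\mathcal B}\;\E\min\Big\{2,\;4D_1\prod_{i=2}^j\tanh D_i\Big\}.
\]
Both factors tend to zero as $j\to\infty$. So $Q_{0,1}^j$ converges in norm to a projection onto the constants. By perturbation theory \cite{Kato}, for $s$ in a complex disc around $0$,
\[
Q_{s,1}^j=\beta(s)^j\big(\Pi(s)+O(q^j)\big),
\]
where $q<1$, the functions $\beta$ and $\Pi$ are analytic, $\beta(0)=1$ and $\Pi(0)1=1$.

Write $t=j+r$ with $r\in[1,2)$. As $s\to0$, we have $Q_{s,r}F_s\to1$ in $\mathcal B$, uniformly in $r$. So on a smaller disc, and for all large $t$,
\[
\big|\beta(s)^{-j}\,\E_he^{sh_t(x)}-1\big|\le\tfrac12 .
\]
Comparison with (i) gives $\log\beta=\cE$. Hence $\log\E_he^{sh_t(x)}-t\cE(s)$ is analytic on that disc and bounded uniformly in large $t$. Cauchy's estimates give (ii). \qed

\appendix
\section{Known results}

\subsection*{The stochastic heat equation}
For (A1) and (A2), see \cite[Sections 2 and 4]{Par22} and \cite[Appendix A]{HDZ}. The first reference takes $L=1$, but its arguments apply to any $L$.

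\smallskip\noindent\textbf{(A1)} For each $t>0$ there is a random kernel $\cZ_t$, almost surely continuous and strictly positive on $[0,L]^2$, such that $Z_t(x)=\int\cZ_t(x,y)Z_0(y)\,\dd y$. Kernels for consecutive time intervals are independent and compose by convolution, and their laws depend only on the lengths of the intervals. The fields $\cZ_t(x,y)$ and $\cZ_t(y,x)$ have the same law, as one sees by reversing time in the chaos expansion.

\smallskip\noindent\textbf{(A2)} Let $h_0=0$ and $p\in\R$. Then $\E_0e^{ph_t(x)}$ is bounded for $x\in[0,L]$ and $t$ in bounded sets, and $\E_0e^{p\|h_t\|}$ is bounded for $t\in[1,2]$. The second bound follows from the first and the H\"older estimates in \cite[Theorem 2.1]{Par22}, by Kolmogorov's criterion for $Z_t$ and $1/Z_t$.

\smallskip\noindent\textbf{(A3)} If $\phi\in C^2[0,L]$ and $\phi'(0)=\phi'(L)=0$, then
\[
\dd\av{Z_t\phi}=\tfrac12\big[\av{Z_t\phi''}-(u-\tfrac12)Z_t(0)\phi(0)-(v-\tfrac12)Z_t(L)\phi(L)\big]\dd t+\dd M_t,
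\]
where $M$ is a continuous local martingale with $\dd[M]_t=\av{Z_t^2\phi^2}\,\dd t$. Indeed, for test functions that satisfy the boundary conditions in \eqref{SHE}, the usual weak formulation holds with no boundary terms. Add to $\phi$ multiples of $\delta(1-x/\delta)_+^3$ and of its reflection so that these conditions hold. Then let $\delta\to0$, using the continuity of $Z$.

\subsection*{The exclusion process}
Let $\theta=\sqrt{L/N}$ and $a_u=\frac12(1+\tanh u\theta)$. Consider functions $H:\{0,\dots,N\}\to\mathbb Z$ with slopes $\eta_j=H(j)-H(j-1)\in\{-1,1\}$. Each local maximum decreases by $2$ at rate $e^\theta/2$, and each local minimum increases by $2$ at rate $e^{-\theta}/2$. At $j=0$ these two rates are multiplied by $a_u$ and $1-a_u$, respectively. At $j=N$ they are multiplied by $a_v$ and $1-a_v$. Define $h^N_t$ by linear interpolation of
\[
h_t^N(\theta^2j)=\theta H_{t/\theta^4}(j)+t\theta^{-4}(\cosh\theta-1).
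\]

\smallskip\noindent\textbf{(A4)} Suppose that $H_0(0)=0$ and that the initial slopes are independent symmetric signs. Then $(h_0^N,h_t^N)$ converges in law, in $C[0,L]^2$, to $(h_0,h_t)$, where $h_0$ has law $W$ and is independent of the noise. This is the theorem of \cite{CS,Par19}. For this parametrization and general $L$, see also \cite{CK} and \cite[Section 2]{Him}.

\subsection*{Whittaker functions}
For $x=(x_{N,1},\dots,x_{N,N})\in\R^N$ and $\la\in\mathbb C^N$, let
\begin{multline*}
\psi_\la(x)=\int\exp\Big(\sum_{k=1}^N\la_k\Big(\sum_{j\le k}x_{k,j}-\sum_{j<k}x_{k-1,j}\Big)\\
-\sum_{j\le k<N}\big(e^{x_{k,j}-x_{k+1,j}}+e^{x_{k+1,j+1}-x_{k,j}}\big)\Big)\prod_{j\le k<N}\dd x_{k,j}.
\end{multline*}
Let $k_t(x,x')$ be the transition density of standard Brownian motion in $\R^N$ killed at rate $V(x)=\sum_{j<N}e^{x_{j+1}-x_j}$.

\smallskip\noindent\textbf{(A5)} The definition gives $|\psi_\la|\le\psi_0$ for imaginary $\la$. It also gives the shift rules $\psi_{\la+c}(x)=e^{c\sum x_j}\psi_\la(x)$ and $\psi_\la(x+c)=e^{c\sum\la_j}\psi_\la(x)$ for scalar $c$. The Whittaker--Plancherel theorem yields \cite{OC,Kat}
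\begin{equation}\label{heat}
k_t(x,x')=\frac1{N!}\int_{(\ii\R)^N}\frac{e^{t\sum\la_j^2/2}\,\psi_{-\la}(x)\psi_\la(x')}{\prod_{j\ne k}\Gamma(\la_j-\la_k)}\,\frac{\dd\la}{(2\pi\ii)^N}.
\end{equation}
If $\operatorname{Re}(a+\alpha_j)>0$ and $\operatorname{Re}(\alpha_j+\alpha_k)>0$ for all $j,k$, then the identity of Bump, Friedberg and Stade \cite[Section 5]{OSZ} states that
\begin{equation}\label{Stade}
\int_{\R^N}e^{-a\alt(x)-e^{-x_N}}\psi_{-\alpha}(x)\,\dd x=\prod_j\Gamma(a+\alpha_j)\prod_{j<k}\Gamma(\alpha_j+\alpha_k).
\end{equation}

\subsection*{Positive operators}
We use the theorems of Jentzsch \cite[Chapter V]{Sch} and Birkhoff \cite{Bir}.

\smallskip\noindent\textbf{(A6)} The spectral radius of a Hilbert--Schmidt operator with a strictly positive kernel is positive. It is an algebraically simple eigenvalue with a positive eigenfunction, and the rest of the spectrum has strictly smaller modulus.

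\smallskip\noindent\textbf{(A7)} The Hilbert distance $d_H(\nu,\nu')\in[0,\infty]$ between positive measures is the infimum of $\log(b/a)$ over $a,b>0$ with $a\nu'\le\nu\le b\nu'$. A kernel $\cZ$ with $\max|\log\cZ|\le D$ satisfies
\[
d_H(\cZ\nu,\cZ\nu')\le\min\{4D,\;\tanh(D)\,d_H(\nu,\nu')\}.
\]

\subsection*{A Szeg\H o-type limit}
We include the short proof of this standard fact.

\begin{lemma}\label{Szego}
For bounded integrable $f\ge0$ on $\R_+$, let
\[
\Delta_\eps(f)=\sum_{n\ge0}\frac1{n!}\int_{\R_+^n}\det[C_\eps(y_j,y_k)]\prod_jf(y_j)\,\dd y_j=\det\big(1+\sqrt f\,C_\eps\sqrt f\big).
\]
Then $\eps\log\Delta_\eps(f)\to\Xi(f)$ as $\eps\to0$.
\end{lemma}

\begin{proof}
Extend $f$ by zero to $\R$. We have
\[
C_\eps(y,y')=\frac1{2\pi}\int_0^\infty e^{-\eps p-\ii p(y-y')}\,\dd p .
\]
So $0\le C_\eps\le1$ on $L^2(\R)$, and $C_\eps^{1/2}gC_\eps^{1/2}$ has trace norm at most $\|g\|_1/(2\pi\eps)$. For a Schwartz function $g$ with Fourier transform $\tilde g$, and with $p_0=p_k$,
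\[
\eps\tr(gC_\eps)^k=\eps\int_{\R_+^k}\prod_{j=1}^ke^{-\eps p_j}\tilde g(p_j-p_{j-1})\frac{\dd p_j}{2\pi}\longrightarrow\frac1{2\pi k}\int_\R g(y)^k\,\dd y .
\]
The limit follows by dominated convergence in the variables $\eps p_1$ and $p_j-p_{j-1}$, $j\ge2$. The trace norm bound extends it to $g=f$. Approximating $x^{-1}\log(1+x)$ uniformly by polynomials on $[0,\sup f]$, we conclude that
\[
\eps\log\Delta_\eps(f)\longrightarrow\frac1{2\pi}\int_0^\infty\!\!\int_0^\infty\log\big(1+f(y)e^{-p}\big)\,\dd p\,\dd y=\Xi(f).\qedhere
\]
\end{proof}

\begin{thebibliography}{99}

\bibitem{Bar} G. Barraquand, \emph{Integral formulas for two-layer Schur and Whittaker processes}, arXiv:2409.08927.

\bibitem{BCY} G. Barraquand, I. Corwin and Z. Yang, \emph{Stationary measures for integrable polymers on a strip}, Invent. Math. 237 (2024), 1567--1641.

\bibitem{BLD22} G. Barraquand and P. Le Doussal, \emph{Steady state of the KPZ equation on an interval and Liouville quantum mechanics}, arXiv:2105.15178.

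\bibitem{BLD25} G. Barraquand and P. Le Doussal, \emph{Large time cumulants of the KPZ equation on an interval}, arXiv:2504.18292.

\bibitem{Bir} G. Birkhoff, \emph{Extensions of Jentzsch's theorem}, Trans. Amer. Math. Soc. 85 (1957), 219--227.

\bibitem{BD} \'E. Brunet and B. Derrida, \emph{Probability distribution of the free energy of a directed polymer in a random medium}, Phys. Rev. E 61 (2000), 6789--6801.

\bibitem{BK} W. Bryc and A. Kuznetsov, \emph{Markov limits of steady states of the KPZ equation on an interval}, arXiv:2109.04462.

\bibitem{BKWW} W. Bryc, A. Kuznetsov, Y. Wang and J. Weso{\l}owski, \emph{Markov processes related to the stationary measure for the open KPZ equation}, Probab. Theory Related Fields 185 (2023), 353--389.

\bibitem{HDZ} A. A. Contreras Hip, S. Das and A. Zitridis, \emph{Fluctuation exponents of the open KPZ equation in the maximal current phase}, arXiv:2508.11094.

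\bibitem{CK} I. Corwin and A. Knizel, \emph{Stationary measure for the open KPZ equation}, Comm. Pure Appl. Math. 77 (2024), 2183--2267.

\bibitem{CS} I. Corwin and H. Shen, \emph{Open ASEP in the weakly asymmetric regime}, Comm. Pure Appl. Math. 71 (2018), 2065--2128.

\bibitem{DGR} A. Dunlap, Y. Gu and T. Rosati, \emph{Invariant measures for the open KPZ equation: an analytic perspective}, arXiv:2512.03328.

\bibitem{GLMV} M. Gorissen, A. Lazarescu, K. Mallick and C. Vanderzande, \emph{Exact current statistics of the asymmetric simple exclusion process with open boundaries}, Phys. Rev. Lett. 109 (2012), 170601.

\bibitem{Him} Z. Himwich, \emph{Stationary measure of the open KPZ equation through the Enaud--Derrida representation}, preprint, 2024.

\bibitem{HW} Z. Himwich and Y. Wang, \emph{The Laplace transform of the stationary measure of the open KPZ equation in the shock region}, arXiv:2610.30699.

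\bibitem{Kato} T. Kato, \emph{Perturbation Theory for Linear Operators}, 2nd ed., Springer, 1976.

\bibitem{Kat} M. Katori, \emph{O'Connell's process as a vicious Brownian motion}, Phys. Rev. E 84 (2011), 061144.

\bibitem{KM} A. Knizel and K. Matetski, \emph{The strong Feller property of the open KPZ equation}, preprint, 2022.

\bibitem{LP} A. Lazarescu and V. Pasquier, \emph{Bethe Ansatz and $Q$-operator for the open ASEP}, J. Phys. A 47 (2014), 295202.

\bibitem{LS} J. L. Lebowitz and H. Spohn, \emph{A Gallavotti--Cohen-type symmetry in the large deviation functional for stochastic dynamics}, J. Stat. Phys. 95 (1999), 333--365.

\bibitem{LeP} \'E. Le Page, \emph{Th\'eor\`emes limites pour les produits de matrices al\'eatoires}, Lecture Notes in Math. 928, Springer, 1982, 258--303.

\bibitem{MP} K. Mallick and S. Prolhac, \emph{Brownian bridges for late time asymptotics of KPZ fluctuations in finite volume}, arXiv:1805.03187.

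\bibitem{NS} N. Nekrasov and S. Shatashvili, \emph{Quantization of integrable systems and four dimensional gauge theories}, arXiv:0908.4052.

\bibitem{OC} N. O'Connell, \emph{Directed polymers and the quantum Toda lattice}, Ann. Probab. 40 (2012), 437--458.

\bibitem{OSZ} N. O'Connell, T. Sepp\"al\"ainen and N. Zygouras, \emph{Geometric RSK correspondence, Whittaker functions and symmetrized random polymers}, Invent. Math. 197 (2014), 361--416.

\bibitem{Par19} S. Parekh, \emph{The KPZ limit of ASEP with boundary}, Comm. Math. Phys. 365 (2019), 569--649.

\bibitem{Par22} S. Parekh, \emph{Ergodicity results for the open KPZ equation}, arXiv:2212.08248.

\bibitem{Sch} H. H. Schaefer, \emph{Banach Lattices and Positive Operators}, Springer, 1974.

\bibitem{SY} D. Schmid and Z. Yang, \emph{Stationary measures of the open KPZ equation: a short proof}, arXiv:2610.37618.

\bibitem{Spo} H. Spohn, \emph{Generalized Gibbs ensembles of the classical Toda chain}, J. Stat. Phys. 180 (2020), 4--22.

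\end{thebibliography}

\end{document}
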